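\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\set}[1]{\left\{#1\right\}_{n=0}^{\infty}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Prob}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\Large ALMOST EVERYWHERE DIVERGENT EXPANSIONS\\ IN\\
\vspace{2mm}ORTHOGONAL POLYNOMIALS}

\vspace{8mm}

Claude. Autonomous unpublished manuscript
\end{center}

\vspace{5mm}

\begin{abstract}
We study the Fourier expansion $\sum c_np_n$ of a function $f$ in the
polynomials $\set{p_n(x)}$, $\deg p_n=n$, which are orthonormal with respect to
a probability measure $\mu$ on $[-1,1]$.

We show that Carleson's theorem does not hold in this generality. There are a
measure $\mu$, without atoms and with support $[-1,1]$, and a continuous function
$f$ for which the partial sums, and even their Ces\`aro means, are unbounded
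$\mu$-almost everywhere. This is the generic behaviour in the sense of Baire.

The condition $\sum\omega(n)c_n^2<\infty$ does not restore convergence if
$\omega(n)=o(\log n)$, and it does not restore summability if
$\omega(n)=o(\log\log n)$.

We also obtain divergence on a set of $\mu$-measure arbitrarily close to $1$ for
measures with $\mu'>0$ almost everywhere, whose recurrence coefficients converge.
\end{abstract}

\vspace{5mm}

{\bf AMS Subject Classification :} Primary 42C10, 42C05, Secondary 33C45, 42C15

\section{Introduction}

In the early twenties H.~Rademacher \cite{Rad} and D.~Menshov \cite{Men} proved
that a series $\sum c_n\varphi_n$ in an arbitrary orthonormal system converges
almost everywhere if
\begin{equation}\label{weyl}
\sum_{n=0}^{\infty}\omega(n)c_n^2<\infty
\end{equation}
holds with $\omega(n)=(\log n)^2$ for large $n$. A few years later Menshov
\cite{Men} and S.~Kaczmarz \cite{Kac} found that $\omega(n)=(\log\log n)^2$ is
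enough for Ces\`aro summability almost everywhere. Menshov's examples show that
neither factor can be lowered for general systems.

Such examples can be made to consist of polynomials, see L.~Leindler \cite{Lei}.
However, the degrees of those polynomials are not prescribed. The situation is
much more rigid for the orthonormal polynomials $\set{p_n(x)}$ of a measure $\mu$
on $[-1,1]$, where $\deg p_n=n$, since the whole system is determined by $\mu$.
For $f\in L^2(\mu)$ we write
\begin{equation}\label{sums}
c_n=\int fp_n\,d\mu,\qquad S_nf=\sum_{k=0}^{n-1}c_kp_k,\qquad
\sigma_nf=\frac{1}{n}\sum_{k=1}^nS_kf.
\end{equation}

For the Chebyshev weight, L.~Carleson's theorem \cite{Car} says that $S_nf\to f$
almost everywhere. H.~Pollard \cite{Pol} carried this over to the Legendre weight
and V.M.~Badkov \cite{Bad} to generalized Jacobi weights. In \cite{GPRV}
J.J.~Guadalupe, M.~P\'erez, F.J.~Ruiz and J.L.~Varona allowed finitely many point
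masses in addition, which covers the polynomials of T.H.~Koornwinder \cite{Koorn}.
The almost everywhere divergent Jacobi series of C.~Meaney \cite{Mea} belong to
functions outside $L^2(\mu)$.

For summability much less has to be assumed. K.~Tandori \cite{Tan} and G.~Freud
\cite{Fre} derived it from a bound $\sum_{k<n}p_k(x)^2=O(n)$. A.~M\'at\'e,
P.~Nevai and V.~Totik \cite{MNT} proved this bound at Lebesgue almost every point
for all measures in the Szeg\H{o} class, and E.~Findley \cite{Fin} localized their
theorem. Recent work in this direction can be found in \cite{Bes} and \cite{BN}.

This leaves the following question. Does the expansion of every $f\in L^2(\mu)$
converge $\mu$-almost everywhere for every $\mu$, and if not, is it at least
Ces\`aro summable $\mu$-almost everywhere? To our knowledge no counterexample to
either statement has been given, and therefore no lower bound for the factor
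$\omega$ in (\ref{weyl}) within the class of orthogonal polynomials. The closest
negative result that we know concerns orthogonal rational functions:
G.~Mnatsakanyan \cite{Mna} showed that the maximal partial sum operators of
Malmquist--Takenaka systems are not uniformly bounded.

In this paper we answer both parts of the question in the negative, even for
continuous $f$. We also show that no factor $o(\log n)$ suffices for convergence
and that no factor $o(\log\log n)$ suffices for summability.

Our method resembles a device of R.~Koekoek \cite{Koe}. He considered an
ultraspherical weight with two equal point masses $M$ in symmetric position. The
orthogonal polynomials then depend polynomially on $M$, and comparing powers of
$M$ splits a problem about them into simpler problems from which $M$ has
disappeared. We use many point masses, whose sizes and mutual distances are powers
of $M$. Comparing the lowest powers splits the least squares problem for $S_nf$
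into independent small problems. Symmetric pairs of equal masses allow us to
prescribe where the measure sits, and additional small masses allow us to
prescribe how long each partial sum persists.

Finally, we show that divergence also occurs for measures whose weight function
is positive almost everywhere.

Two questions are not settled here. We do not decide which factors between
$\log n$ and $(\log n)^2$ suffice for convergence, nor the corresponding question
for summability. Further, our constructions place the divergence on singular
measures. They say nothing about convergence almost everywhere with respect to the
absolutely continuous part of $\mu$.

\section{Some classical results}

Here we fix our notation and collect the standard facts that are needed later.
General references are \cite{Alex} and \cite{Szego}.

By $\Pol_n$ we denote the polynomials of degree less than $n$, and by $\Prob$ the
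Borel probability measures on $[-1,1]$. Measures always carry the weak topology.
Then $\Prob$ is compact and metrizable, and the measures consisting of finitely
many atoms in $(-1,1)$ are dense. A set is {\em residual} if it contains a
countable intersection of dense open sets.

If $\mu$ is a finite measure with at least $n$ points in its support, then
$S_nf=S_n^{\mu}f$ is the best approximation to $f$ from $\Pol_n$ in $L^2(\mu)$. It
does not change when $\mu$ is multiplied by a constant. We put $S_0f=0$.

The coefficients of $S_n^{\mu}f$ solve a linear system whose matrix is the Hankel
matrix of the moments. So for continuous $f$ they depend continuously on $\mu$.
Moreover, $\mu\mapsto\mu(O)$ is lower semicontinuous for open sets $O$. Let $T_n$
stand for either $S_n$ or $\sigma_n$. It follows that, for fixed continuous $f$
and fixed $L$, $A$ and $B$, the measures with at least $L$ points in their support
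and with
\begin{equation}\label{open}
\mu\Big\{x:\max_{n\le L}|T_n^{\mu}f(x)|>A\Big\}>B
\end{equation}
form an open set.

We will use the following remark several times. If $n$ vectors in a fixed
Euclidean space converge to $n$ linearly independent vectors, then the orthogonal
projections onto their spans converge as well.

Let $J$ be a real symmetric tridiagonal matrix, with rows numbered
$0,\ldots,N-1$, whose entries next to the diagonal are nonzero. Its eigenvalues
are simple. If $v_x$ is a unit eigenvector for the eigenvalue $x$, then
$v_x(0)\ne0$ and
\begin{equation}\label{jac}
v_x(k)=v_x(0)\pi_k(x),\qquad\sum_xv_x(k)v_x(l)=\delta_{kl},
\end{equation}
where $\pi_k$ is a polynomial of exact degree $k$.

For $N=2^d$ there are $N-1$ dyadic intervals $I\subset\{0,\ldots,N-1\}$ with
$|I|\ge2$. The Haar vector $h_I$ equals $|I|^{-1/2}$ on the left half of $I$,
$-|I|^{-1/2}$ on the right half and $0$ elsewhere. Together with the constant
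vector $N^{-1/2}$ these vectors form an orthonormal basis. Let $k(I)$ be the first
element of the right half of $I$. Then $k(I)$ takes each of the values
$1,\ldots,N-1$ once, and
\begin{equation}\label{haar}
\sum_I|I|=dN,\qquad
0\le\sum_{j<k}h_I(j)\le\tfrac12|I|^{1/2},
\end{equation}
with equality on the right for $k=k(I)$.

In section 6 we need the kernel $K_n(x,z)=\sum_{k<n}p_k(x)\overline{p_k(z)}$, which
reproduces $\Pol_n$ and satisfies
\begin{equation}\label{chr}
|F(z)|^2\le K_n(z,z)\int|F|^2\,d\mu,\qquad F\in\Pol_n,
\end{equation}
and the recurrence relation
\begin{equation}\label{rec}
xp_n(x)=\alpha_{n+1}p_{n+1}(x)+\beta_np_n(x)+\alpha_np_{n-1}(x),
\end{equation}
whose coefficients are bounded. By a theorem of J.~Dombrowski \cite{Dom},
$\inf\alpha_n>0$ if $\mu$ has a nonzero absolutely continuous part. By a theorem of
E.A.~Rakhmanov \cite{Rak}, $\alpha_n\to\frac12$ and $\beta_n\to0$ if $\mu\in\Prob$
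and $\mu'>0$ at Lebesgue almost every point of $[-1,1]$.

\section{The divergent expansions}

From now on $\omega$ denotes a nondecreasing sequence with $\omega(0)\ge1$. Our main
result reads as follows.

\begin{theorem}\label{main}
There is a residual subset of $\Prob$ in which every measure $\mu$ has support
$[-1,1]$, has no atoms, and has the following properties.

{\rm(a)} If $\omega(n)=o(\log n)$, then there is an $f\in C[-1,1]$ which satisfies
{\rm(\ref{weyl})} and
$$\limsup_{n\to\infty}|S_nf(x)|=\infty\quad\mbox{for $\mu$-almost every }x.$$

{\rm(b)} If $\omega(n)=o(\log\log n)$, then there is an $f\in C[-1,1]$ which
satisfies {\rm(\ref{weyl})} and
$$\limsup_{n\to\infty}|\sigma_nf(x)|=\infty\quad\mbox{for $\mu$-almost every }x.$$

{\rm(c)} The functions $f$ for which both upper limits are infinite $\mu$-almost
everywhere form a residual subset of $C[-1,1]$.
\end{theorem}

By a theorem of A.~Zygmund \cite{Zyg}, an orthogonal series with square summable
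coefficients that is Abel summable on a set is Ces\`aro summable almost everywhere
on that set. So the series in (b) and (c) are $\mu$-almost nowhere Abel summable,
and $\mu$-almost nowhere summable by a Ces\`aro method of any order.

We will deduce theorem \ref{main} from two theorems about finitely many point
masses. For an integer $d\ge2$ we put
\begin{equation}\label{par}
N=2^d,\qquad P=2N,\qquad\eta=d^{-1/2},\qquad
A=\tfrac12\sqrt{\eta d}=\tfrac12d^{1/4}.
\end{equation}

\begin{theorem}\label{block}
For every $d\ge2$ there are a probability measure $\nu$ consisting of $P$ real
atoms $y_0,\ldots,y_{P-1}$, a function $\phi$ on these atoms with
$$|\phi|\le1,\qquad\int\phi\,d\nu=0,\qquad\int\phi^2\,d\nu=\eta,$$
and a set $G$ of atoms with $\nu(G)=1-\eta$, such that for every $y\in G$ there is a
sign $t=\pm1$ with
\begin{equation}\label{peak}
\max_{k\le P}\,tS_k^{\nu}\phi(y)>A,\qquad\min_{k\le P}\,tS_k^{\nu}\phi(y)>-A/4.
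\end{equation}
\end{theorem}

Section 4 contains the proof.

Next we insert a small copy of $\nu$ at each atom of a given measure
$\tau=\sum_{i=1}^Lm_i\delta_{a_i}\in\Prob$, where $m_i>0$ and the $a_i\in(-1,1)$ are
distinct. We also add a finite, possibly empty, set $Z\subset(-1,1)$ of auxiliary
points different from the $a_i$. To each $z\in Z$ we attach a positive odd integer
$e(z)$. With $s_i=2P^i$ and small $M>0$ we define
$$z_{ik}=a_i+M^{s_i}y_k,\qquad e(z_{ik})=ks_i,\qquad 1\le i\le L,\quad 0\le k<P,$$
and
\begin{equation}\label{tauM}
\tau_M=\sum_{i,k}m_i\nu(\{y_k\})\delta_{z_{ik}}+\sum_{z\in Z}M^{2e(z)}\delta_z.
\end{equation}
We call $\{z_{i0},\ldots,z_{i,P-1}\}$ the $i$th cluster. Note that the numbers
$e(z_{ik})$ with $k\ge1$ are even and pairwise distinct.

We list the $L'=LP+|Z|$ atoms of $\tau_M$ by nondecreasing value of $e$, breaking
ties in a way that does not depend on $M$. Let $k_i(n)$ be the number of atoms of
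the $i$th cluster among the first $n$ atoms of this list.

\begin{theorem}\label{insert}
Let $f(z_{ik})=\phi(y_k)$ for all $i,k$ and let $f=0$ on $Z$. Then
$$\lim_{M\to0}S_n^{\tau_M}f(z_{ik})=S_{k_i(n)}^{\nu}\phi(y_k)$$
for all $i,k$ and $1\le n\le L'$.
\end{theorem}

We prove this in section 5.

To pass from large partial sums to divergence we use a category argument which
goes back to S.~Banach and S.~Saks \cite{Saks}. For a finite measure $\mu$ on
$[-1,1]$ with infinite support, let $X$ be the closure of the polynomials in the
Banach space of continuous functions with finite norm
$$\|f\|=\max_{[-1,1]}|f|+\Big(\sum_{n=0}^{\infty}\omega(n)c_n^2\Big)^{1/2}.$$
For $\omega=1$ this is $C[-1,1]$ with an equivalent norm.

\begin{lemma}\label{baire}
Suppose that there are $f_j\in X$ and $A_j>0$ with $\|f_j\|/A_j\to0$ and
$$\liminf_{j\to\infty}\mu\Big\{\sup_n|T_nf_j|>A_j\Big\}\ge B.$$
Then $\mu\{\sup_n|T_nf|=\infty\}\ge B$ for all $f$ in a residual subset of $X$.
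\end{lemma}

For $\lambda=1,2,\ldots$ let $Y_{\lambda}$ be the set of $f\in X$ with
$\mu\{\sup_n|T_nf|>\lambda\}>B-1/\lambda$. If $f\in Y_{\lambda}$, the same inequality
holds with the supremum restricted to finitely many $n$ and with a level slightly
above $\lambda$. Each $T_n$ maps $X$ continuously into $C[-1,1]$, so $Y_{\lambda}$ is
open. For a polynomial $q$ the number $C=\sup_n\max|T_nq|$ is finite. The functions
$q+(\lambda+C)f_j/A_j$ tend to $q$ and lie in $Y_{\lambda}$ for large $j$. So
$Y_{\lambda}$ is dense, and the intersection of the sets $Y_{\lambda}$ has the
required property. This proves the lemma.

\vspace{3mm}

We now derive theorem \ref{main}. Cases (a) and (b) are treated together, with
$$T_n=S_n,\quad\Lambda_d=2^{2d+2}\quad\mbox{in case (a)},\qquad
T_n=\sigma_n,\quad\Lambda_d=2^{2^{2d+2}}\quad\mbox{in case (b)}.$$
Let $O_d$ be the set of $\mu\in\Prob$ for which there are a polynomial $f$ and an
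integer $L'\le\Lambda_d$ such that $\supp\mu$ has at least $L'$ points,
\begin{equation}\label{small}
\max_{[-1,1]}|f|<2,\qquad\int f^2\,d\mu<2\eta,\qquad
(1+\deg f)\int(f-S_{L'}f)^2\,d\mu<\eta
\end{equation}
and
\begin{equation}\label{large}
\mu\Big\{\max_{n\le L'}|T_nf|>A/4\Big\}>1-2\eta.
\end{equation}
By section 2 the set $O_d$ is open. We claim that a measure $\tau$ with $L$ atoms,
as above, lies in the closure of $O_d$ whenever $d\ge\max(L,2)$.

In case (a) we take $Z=\emptyset$, so that $L'=LP\le\Lambda_d$. For each $i$ the
number $k_i(n)$ runs through all the values $1,\ldots,P$. Hence theorems
\ref{block} and \ref{insert} give
$$\max_{n\le L'}|S_nf(z_{il})|>A\quad\mbox{ for all $i$ and all }y_l\in G,$$
provided that $M$ is small.

In case (b) we go through the atoms $z_{ik}$ with $k\ge1$ in increasing order of
$e$. If such an atom receives position $n$ in the list, we put $n$ new points $z$
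into $Z$, all with $e(z)=e(z_{ik})+1$. They occupy the positions $n+1,\ldots,2n$.
Each of these $L(P-1)$ steps changes the length $r$ of the list into $2(r+1)$, and
we start from $r=L$. Therefore
$$L'=(L+2)2^{L(P-1)}-2\le2^{LP+1}\le\Lambda_d.$$
Let $y_l\in G$, and choose $t$ as in (\ref{peak}) and $k$ with
$tS_k^{\nu}\phi(y_l)>A$. Since $S_1^{\nu}\phi=0$ we have $k\ge2$. If $n$ is the
position of $z_{i,k-1}$, then $k_i(r)=k$ for $n\le r\le2n$. So theorem \ref{insert}
and (\ref{peak}) yield
$$\lim_{M\to0}t\,\sigma_{2n}f(z_{il})\ge\frac{(n+1)A-(n-1)A/4}{2n}>\frac{A}{4}.$$

In both cases let $\mu_M$ be $\tau_M$ divided by its total mass. As $M\to0$ we have
$\mu_M\to\tau$ and $\int f^2\,d\mu_M\to\eta$, and the mass of the atoms $z_{il}$ with
$y_l\in G$ tends to $1-\eta$. Further $S_{L'}f=f$ on $\supp\mu_M$. For each fixed $M$
the values of $f$ on $\supp\mu_M$ are taken by a polynomial of modulus less than $2$
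on $[-1,1]$: approximate a continuous extension of modulus at most $1$, and correct
the error by Lagrange interpolation. Hence $\mu_M\in O_d$ for small $M$, which
proves the claim.

It follows that $\bigcup_{d\ge d_0}O_d$ is open and dense for every $d_0$. The
measures which charge a given open subinterval with rational endpoints also form a
dense open set. So do the measures all of whose atoms are smaller than a given
$1/j$. Hence there is a residual set of measures which have support $[-1,1]$, have
no atoms, and belong to infinitely many of the sets $O_d$ in case (a) as well as in
case (b).

Let $\mu$ be such a measure. For $\mu\in O_d$ let $f_d$ be a polynomial as in
(\ref{small}) and (\ref{large}). With $C=\sup_n\omega(n)/(n+1)$ its coefficients
satisfy
$$\sum_{n=0}^{\infty}\omega(n)c_n^2\le\omega(L')\int f_d^2\,d\mu+
\omega(\deg f_d)\int(f_d-S_{L'}f_d)^2\,d\mu\le\eta\,\big(2\omega(\Lambda_d)+C\big).$$
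In either case the hypothesis on $\omega$ implies that $\omega(\Lambda_d)=o(d)$.
Since $A^2=\eta d/4\to\infty$, we get $\|f_d\|/A\to0$ as $d\to\infty$ through the
values with $\mu\in O_d$. Now (\ref{large}) and lemma \ref{baire} with $B=1$ give (a)
and (b). The choice $\omega=1$ gives (c).

\section{Proof of theorem \ref{block}.}

The proof has two steps. We first construct a tridiagonal matrix whose
eigenvectors are close to the Haar vectors, and then a measure whose orthogonal
polynomials contain these eigenvectors.

The matrix describes a chain with hierarchically decreasing couplings. Chains of
this kind are known from statistical physics, see B.A.~Huberman and M.~Kerszberg
\cite{HK}. We number the dyadic intervals $I_1,\ldots,I_{N-1}$ by nondecreasing
length. For $u\in\mathbb{R}^N$ and $0<M<1$ we put
$$\Delta_j(u)=u(k(I_j))-u(k(I_j)-1),\qquad
Q_M(u)=\sum_{j=1}^{N-1}M^j\Delta_j(u)^2.$$
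The matrix $J$ of the quadratic form $Q_M$ is tridiagonal with nonzero entries next
to the diagonal. Its smallest eigenvalue is $0$, with the constant eigenvector
$v_0=N^{-1/2}$.

For $0\le j<N$ let
$$W_j=\{u:\Delta_1(u)=\cdots=\Delta_j(u)=0\},$$
a space of dimension $N-j$. The vector $h_I$ has jumps only at $k(I)$ and at the ends
of $I$. An end of $I$ which is not an end of $\{0,\ldots,N-1\}$ is the middle of a
strictly longer dyadic interval. Hence $h_{I_i}\in W_j$ for $i>j$. By counting
dimensions we see that these Haar vectors and $v_0$ span $W_j$.

Let $V_j$ be the span of the eigenvectors belonging to the $N-j$ smallest
eigenvalues of $J$. On $W_j$ we have $Q_M(u)\le4M^{j+1}\|u\|^2$. By the minimax
principle the same inequality holds on $V_j$. Comparing the powers of $M$, we find
for every unit vector $u\in V_j$ that
$$\Delta_l(u)^2\le4M^{j+1-l}\le4M,\qquad l\le j.$$
Since $V_j$ and $W_j$ have the same dimension, the projection onto $V_j$ tends to the
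projection onto $W_j$ as $M\to0$. Thus the unit eigenvector in $V_{j-1}$ orthogonal to
$V_j$ tends, with the right choice of sign, to $h_{I_j}$.

So we can denote the nonzero eigenvalues by $x_I$ and choose the unit eigenvectors
in such a way that $v_{x_I}\to h_I$. We give the eigenvalues the masses
$$m(0)=\eta,\qquad m(x_I)=(1-\eta)\frac{|I|}{dN},$$
whose sum is $1$ by (\ref{haar}). Consider the numbers
\begin{equation}\label{tent}
E_I(k)=\Big(\frac{\eta}{Nm(x_I)}\Big)^{1/2}\sum_{j<k}v_{x_I}(j),\qquad0\le k\le N.
\end{equation}
By (\ref{haar}) their limits for $M\to0$ are nonnegative, and the limit for $k=k(I)$
equals $\frac12\sqrt{\eta d/(1-\eta)}>A$. We now fix $M$ so small that
\begin{equation}\label{tent2}
E_I(k(I))>A,\qquad E_I(k)>-A/4\qquad\mbox{for all $I$ and $k$.}
\end{equation}

In the second step we replace each eigenvalue by a symmetric pair of equal masses.
Let $R$ be the monic polynomial of degree $N$ whose zeros are the eigenvalues of
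$J$, and let
$$\gamma_x=\frac{v_x(0)}{\sqrt{m(x)}\,R'(x)}\ne0$$
for each eigenvalue $x$. For small $\eps>0$ let $\nu$ be the measure with mass $m(x)/2$
at each of the $2N$ distinct points
$$y=x+t\eps\gamma_x,\qquad t=\pm1.$$
We regard the elements of $L^2(\nu)$ as functions of the pair $(x,t)$. Then the inner
product does not depend on $\eps$.

With $\pi_j$ as in (\ref{jac}), the polynomials
$$1,\;y,\;\ldots,\;y^{N-1},\qquad
\frac{R(y)\pi_0(y)}{\eps},\;\ldots,\;\frac{R(y)\pi_{N-1}(y)}{\eps}$$
have the degrees $0,1,\ldots,2N-1$. As $\eps\to0$ the first $N$ of them tend to a basis
of the functions which are even in $t$. The others tend to the odd functions
$$\psi_j(x,t)=t\gamma_xR'(x)\pi_j(x)=\frac{t\,v_x(j)}{\sqrt{m(x)}},\qquad0\le j<N.$$
By (\ref{jac}) the $\psi_j$ are orthonormal, and they are orthogonal to all even
functions.

Now we define $\phi(0,t)=t$ and $\phi(x_I,t)=0$, and we let $G$ consist of the points
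$(x_I,t)$. Then $|\phi|\le1$, $\int\phi\,d\nu=0$, $\int\phi^2\,d\nu=\eta$ and
$\nu(G)=1-\eta$. The function $\phi$ is odd, and
$$\int\phi\psi_j\,d\nu=\sqrt{m(0)}\,v_0(j)=\sqrt{\eta/N}$$
for every $j$. By the remark on projections in section 2 we obtain
$S_n^{\nu}\phi\to0$ for $n\le N$ and
$$\lim_{\eps\to0}S_{N+k}^{\nu}\phi(x_I,t)=\sqrt{\eta/N}\sum_{j<k}\psi_j(x_I,t)
=tE_I(k),\qquad0\le k\le N.$$
In view of (\ref{tent2}) this gives (\ref{peak}) for small $\eps$, and theorem
\ref{block} follows.

\section{Proof of theorem \ref{insert}.}

Let $u_1,\ldots,u_{L'}$ be the list of the atoms of $\tau_M$. We identify a function
$F$ on these atoms with the vector
$$\Big(\sqrt{\tau_M(\{u_q\})}\,F(u_q)\Big)_{q=1}^{L'}.$$
In this way $L^2(\tau_M)$ becomes a fixed Euclidean space and $f$ becomes a fixed
vector. The space $\Pol_n$ is spanned by the Newton polynomials
$$B_r(x)=\prod_{q<r}(x-u_q),\qquad1\le r\le n.$$
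The entries of the vector $B_r$ are polynomials in $M$, and we determine their
lowest powers.

At a point $z\in Z$ the entry is $0$ if $z$ precedes $u_r$ in the list. Otherwise it
equals
\begin{equation}\label{entryZ}
M^{e(z)}\big(c_z+O(M)\big),\qquad c_z\ne0,
\end{equation}
and we have $e(z)\ge e(u_r)$.

Next consider the $i$th cluster and put $k=k_i(r-1)$. The atoms of this cluster
which precede $u_r$ are $z_{i0},\ldots,z_{i,k-1}$. If $k=P$, all entries on the cluster
are $0$. If $k<P$, the entry at $z_{il}$ equals
\begin{equation}\label{entryC}
M^{ks_i}\big(c_i+O(M)\big)\sqrt{m_i\nu(\{y_l\})}\prod_{j<k}(y_l-y_j).
\end{equation}
Here $c_i$ is the product of the limits of $a_i-u_q$ over those $q<r$ for which $u_q$ is
outside the cluster. It is nonzero and does not depend on $l$. Since $z_{ik}$ does not
precede $u_r$, we have $ks_i=e(z_{ik})\ge e(u_r)$.

It follows that the vector $M^{-e(u_r)}B_r$ has a limit $b_r$ for $M\to0$. This limit
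vanishes at $u_1,\ldots,u_{r-1}$ but not at $u_r$. Therefore $b_1,\ldots,b_{L'}$ are
linearly independent, and $S_n^{\tau_M}$ converges to the projection onto the span of
$b_1,\ldots,b_n$.

An entry (\ref{entryZ}) or (\ref{entryC}) contributes to $b_r$ only if its exponent
equals $e(u_r)$. There are three cases.
\begin{itemize}
\item If $r\le L$, then $e(u_r)=0$. The vector $b_r$ vanishes on $Z$ and represents a
function which is constant on each cluster. By linear independence
$b_1,\ldots,b_L$ span all such vectors.
\item If $u_r\in Z$, then $e(u_r)$ is odd. All the exponents $ks_i$ are even, so $b_r$
vanishes on every cluster.
\item If $u_r=z_{ik}$ with $k\ge1$, then no other atom has the same value of $e$. So
$b_r$ vanishes outside the $i$th cluster, and on this cluster it represents a
polynomial in $y$ of exact degree $k$.
\end{itemize}

For $n\ge L$ the span of $b_1,\ldots,b_n$ is therefore the orthogonal sum of the spaces
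$\Pol_{k_i(n)}$ on the separate clusters and a space of vectors supported on $Z$. On the
$i$th cluster the inner product is $m_i$ times that of $L^2(\nu)$. Hence the projection
of $f$ equals $S_{k_i(n)}^{\nu}\phi$ there. The masses of the atoms $z_{ik}$ do not depend
on $M$, so convergence of the vectors implies convergence of the values at these
atoms.

For $n<L$ we use $\int\phi\,d\nu=0$. It shows that $f$ is orthogonal to
$b_1,\ldots,b_L$, so the limit is $0$. This agrees with the assertion, because
$k_i(n)\le1$ and $S_0^{\nu}\phi=S_1^{\nu}\phi=0$. Theorem \ref{insert} is proved.

\section{Divergent expansions for measures with $\mu'>0$}

One might suspect that the divergence in theorem \ref{main} is caused by
degenerating recurrence coefficients. The last theorem shows that it also occurs
when these coefficients have the same limits as in the classical case.

\begin{theorem}\label{erdos}
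For every $\eps>0$ there is a measure $\mu\in\Prob$ with $\mu'>0$ at Lebesgue almost
every point of $[-1,1]$, and hence with $\alpha_n\to\frac12$ and $\beta_n\to0$, such that
$$\mu\Big\{\limsup_{n\to\infty}|S_nf|=\infty\Big\}\ge1-\eps$$
for all $f$ in a residual subset of $C[-1,1]$.
\end{theorem}

We need a version of theorem \ref{insert} in which the rest of the measure has
infinite support. Again $\nu$ and $\phi$ are those of theorem \ref{block}.

\begin{lemma}\label{back}
Let $\rho$ be a finite measure on $[-1,1]$ with nonzero absolutely continuous part. Let
$a\in(-1,1)\setminus\supp\rho$, $m>0$ and
$$\rho_M=\rho+m\sum_{j=0}^{P-1}\nu(\{y_j\})\delta_{a+My_j}.$$
Let $f=0$ on $\supp\rho$ and $f(a+My_j)=\phi(y_j)$. Then for each $k\in\{1,\ldots,P\}$
there are integers $n=n(M)$, tending to infinity as $M\to0$, with
$$\lim_{M\to0}S_n^{\rho_M}f(a+My_j)=S_k^{\nu}\phi(y_j),\qquad0\le j<P.$$
\end{lemma}

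Let $K_n$ be the kernel of $\rho$, let $D_n=K_n(a,a)$, and let $r$ be the distance from
$a$ to $\supp\rho$. Applying (\ref{chr}) to the powers of $1-(x-a)^2/4$, we see that $D_n$
grows at least exponentially. By (\ref{rec}) and Dombrowski's theorem the quotients
$D_{n+1}/D_n$ are bounded.

We first show that $K_n(\zeta,z)\ne0$ if $z$ and $\zeta$ lie in the complex disc of radius
$r/2$ about $a$. Otherwise $K_n(x,z)=(x-\zeta)Q(x)$ with $Q\in\Pol_{n-1}$, $Q\ne0$. The
reproducing property, applied to $(x-z)Q(x)$, gives
$$\int(x-z)\overline{(x-\zeta)}\,|Q(x)|^2\,d\rho(x)=0.$$
On $\supp\rho$ the quotients $(x-z)/(x-a)$ and $(x-\zeta)/(x-a)$ have arguments of
modulus at most $\pi/6$. So the integral has a positive real part, which is a
contradiction.

Factorizing $K_n(\cdot,z)$ over its zeros, we now find for $|z-a|\le1/n\le r/2$ that
$$K_n(z,z)\le\Big(1+\frac{2}{nr}\Big)^n|K_n(a,z)|\le e^{2/r}\sqrt{D_nK_n(z,z)}.$$
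Hence
\begin{equation}\label{disc}
K_n(z,z)\le e^{4/r}D_n,\qquad|z-a|\le1/n\le r/2.
\end{equation}

Let $l$ be the least integer with $D_l\ge M^{1-2k}$, and put $n=l+k-1$. Then
$$n\to\infty,\qquad n=O(\log(1/M)),\qquad D_n=O(M^{1-2k}).$$
With $q=S_k^{\nu}\phi\in\Pol_k$ we consider
$$H(x)=q\Big(\frac{x-a}{M}\Big)\frac{K_l(x,a)}{D_l}\in\Pol_n.$$
It satisfies $\int H^2\,d\rho=O(M^{2-2k}/D_l)=O(M)$. Moreover $H(a+My_j)\to q(y_j)$, because
the zeros of $K_l(\cdot,a)$ are at distance at least $r/2$ from $a$ and $lM\to0$. The
polynomial $F=S_n^{\rho_M}f$ approximates $f$ at least as well as $H$ does, so
\begin{equation}\label{best}
\int F^2\,d\rho+m\int\big(F(a+My)-\phi(y)\big)^2\,d\nu(y)\le m\int(q-\phi)^2\,d\nu+o(1).
\end{equation}
In particular $\int F^2\,d\rho$ is bounded. By (\ref{chr}), (\ref{disc}) and Cauchy's
estimates, $F$ differs from its Taylor polynomial of degree $k-1$ about $a$ by
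$$O\big(D_n^{1/2}(nM)^k\big)=O\big(n^kM^{1/2}\big)=o(1)$$
at the points $a+My_j$. So the distance in $L^2(\nu)$ from $y\mapsto F(a+My)$ to $\Pol_k$
tends to $0$. Since $q$ is the projection of $\phi$ onto $\Pol_k$, inequality
(\ref{best}) and Pythagoras' theorem give $F(a+My_j)\to q(y_j)$. This proves the lemma.

\vspace{3mm}

Now let $\rho\ne0$ be absolutely continuous, and let
$\tau=\sum_{i=1}^Lm_i\delta_{a_i}\in\Prob$ have its atoms in $(-1,1)\setminus\supp\rho$. We
claim that for every $d\ge2$ there are a measure $\tau'$ of the same kind, arbitrarily
close to $\tau$, a continuous function $F$ with $|F|\le1$ and an integer $L'$ such that
\begin{equation}\label{stage}
\mu\Big\{\max_{n\le L'}|S_n^{\mu}F|>A\Big\}>1-2\eta
\end{equation}
holds for $\mu=\rho+\tau'$.

We choose disjoint open intervals $U_i\subset(-1,1)\setminus\supp\rho$ with $a_i\in U_i$.
For $i=1,\ldots,L$ in turn we replace the atom $a_i$ by a cluster $a_i+M_iy_j$ in $U_i$, as
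in lemma \ref{back}. Let $f_i$ be continuous with $|f_i|\le1$, equal to $\phi(y_j)$ at
$a_i+M_iy_j$ and equal to $0$ outside $U_i$. We put $F_0=0$ and $F_i=f_1+\cdots+f_i$.

We show by induction that, for small $M_i$, the following holds after step $i$: at each
atom of the first $i$ clusters which corresponds to a point of $G$, some partial sum
$S_nF_i$ exceeds $A$ in modulus.

For the earlier clusters only finitely many indices $n$ are involved. As $M_i\to0$ the
measure tends to the previous one. Since $\int\phi\,d\nu=0$, the integral of $f_i$ against
any fixed polynomial tends to $0$. So for these $n$ the polynomial $S_nF_i$ tends to the
previous $S_nF_{i-1}$, and the strict inequalities persist.

For the new cluster we take the indices $n$ from lemma \ref{back}, applied with all the
rest of the measure in the role of $\rho$. These indices tend to infinity and $F_{i-1}$ is
a fixed continuous function. So $S_nF_{i-1}-F_{i-1}$ tends to $0$ in the $L^2$ norm, by
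Weierstrass' theorem. The new atoms have fixed masses and $F_{i-1}$ vanishes on $U_i$, so
$S_nF_{i-1}$ tends to $0$ at these atoms. Lemma \ref{back} and (\ref{peak}) then give the
required inequality.

After $L$ steps the atoms corresponding to $G$ have total mass $1-\eta$. This proves the
claim with $F=F_L$.

Finally we iterate this construction in the compact space of measures on $[-1,1]$ with
total mass at most $1+\eps$. We start from $\mu_1=\rho_1+\tau_1$, where $\tau_1=\delta_0$ and
$\rho_1$ is a multiple of Lebesgue measure on $[\frac12,1]$ with mass less than $\eps$. Let
$\mathcal{U}_1$ be the whole space.

Suppose that $\mu_{d-1}=\rho_{d-1}+\tau_{d-1}$ and a closed neighbourhood
$\mathcal{U}_{d-1}$ of it have been chosen. The claim gives a measure $\rho_{d-1}+\tau_d$ in
the interior of $\mathcal{U}_{d-1}$ and a function $F^{(d)}$ for which (\ref{stage}) holds.
We obtain $\rho_d$ by adding to $\rho_{d-1}$ a positive multiple of Lebesgue measure on a
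compact subset of $[-1,1]$ which avoids the atoms of $\tau_d$ and has Lebesgue measure
greater than $2-1/d$. We take this multiple so small that $\rho_d$ has mass less than
$\eps$ and $\mu_d=\rho_d+\tau_d$ is still an interior point of $\mathcal{U}_{d-1}$ satisfying
(\ref{stage}). By (\ref{open}) there is a closed neighbourhood
$\mathcal{U}_d\subset\mathcal{U}_{d-1}$ of $\mu_d$ on which (\ref{stage}) holds for $F^{(d)}$.

Let $\mu$ be a limit point of the sequence $\mu_d$. Then $\mu\ge\rho_d$ for every $d$, so
$\mu'>0$ almost everywhere. Also $\mu$ lies in every $\mathcal{U}_d$. Since $A\to\infty$ and
$\eta\to0$ as $d\to\infty$, lemma \ref{baire} with $\omega=1$ and $B=1$ shows that
$$\mu\Big\{\limsup_{n\to\infty}|S_nf|=\infty\Big\}\ge1$$
for all $f$ in a residual subset of $C[-1,1]$. Dividing $\mu$ by its total mass, which is at
most $1+\eps$, we obtain theorem \ref{erdos}.

\end{document}
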